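\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\bx}{\mathbf x}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sine}{\mathsf{sine}}
\newcommand{\Var}{\mathrm{Var}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The log-correlated Gaussian limit for a tagged particle in the infinite-dimensional Dyson model at every $\beta>0$}
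\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 60B20, 82C22}
\keywords{Dyson Brownian motion, sine process, tagged particle, central limit theorem, log-correlated field}

\begin{document}

\begin{abstract}
We determine the long-time fluctuations of a tagged particle in infinite-dimensional Dyson Brownian motion at every inverse temperature $\beta>0$. From any initial configuration $x_j=j+O(|j|^\gamma)$ with $\gamma<1$, the centred position is an explicit log-correlated Gaussian process plus a stationary corrector, up to a polynomially small error. For the system started from $\sine_\beta$, this extends to all $\beta$ the central limit theorem and the singular Gaussian scaling limit proved by Osada and Suzuki for $\beta=2$. It also gives the variance $\frac{2}{\beta\pi^2}\log t+\mathrm{const}+o(1)$, convergence of all higher cumulants, a Berry--Esseen bound, convergence without normalisation to a log-correlated field, and the almost sure growth of the running maximum.
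\end{abstract}

\maketitle

\section{Introduction}

When particles on a line keep their order, one of them can travel far only if its neighbours do. The motion of a tagged particle is therefore governed by collective density fluctuations. For Brownian particles that reflect off each other, Harris~\cite{Harris} proved Gaussian fluctuations of order $t^{1/4}$. D\"urr, Goldstein and Lebowitz~\cite{DGL} obtained fractional Brownian motions as scaling limits of colliding systems, and asked about the endpoint of Hurst parameter zero.

Logarithmic repulsion leads to this endpoint. For the stationary infinite Dyson model at $\beta=2$, Spohn~\cite{Spohn} found that the variance of the displacement grows like $\pi^{-2}\log t$. Osada and Suzuki~\cite{OS} recently proved the corresponding central limit theorem (CLT), and showed that the multi-time limit is the Gaussian field with covariance $\frac12+\frac12\1_{\{u=v\}}$. Their proof uses the determinantal structure of the stationary process at $\beta=2$. For general $\beta$, Gaussian fluctuations with logarithmic variance were predicted by Dandekar, Krapivsky and Mallick~\cite{DKM}.

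In this paper we treat every $\beta>0$, in and out of equilibrium. We express the tagged particle directly in terms of the driving noise, with an error that tends to zero without any normalisation.

\bigskip
\paragraph{\bf Main results}
A \emph{configuration} is a nondecreasing sequence $\bx=(x_j)_{j\in\Z}$ with $x_j\to\pm\infty$ as $j\to\pm\infty$. Put
$$
I(u)=\sup\{j:x_j\le u\},\qquad h(u)=I(u)+\tfrac12-u,\qquad
\|\bx\|_\gamma=1\vee\sup_{u\in\R}\frac{|h(u)|}{(1+|u|)^\gamma}.
$$
We call $\bx$ \emph{admissible} if $\|\bx\|_\gamma<\infty$ for some $\gamma<1$, that is, if $x_j=j+O(|j|^\gamma)$. The Dyson model is
\begin{equation}\label{e:SDE}
\dd X_j=\dd B_j+F_j(X)\dd t,\qquad
F_j(\bx)=\frac\beta2\lim_{n\to\infty}\sum_{|k|\le n,\ k\ne j}\frac1{x_j-x_k},\qquad j\in\Z,
\end{equation}
where the $B_j$ are independent $(\cF_t)$-Brownian motions. For admissible $\bx$, truncating the sum by distance gives the same drift. A \emph{solution} is an adapted configuration-valued process with continuous coordinates which satisfies \eqref{e:SDE} and, for some $\gamma'<1$ and all $j$ and $T$,
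\begin{equation}\label{e:class}
\int_0^T\frac{\dd s}{X_{j+1}(s)-X_j(s)}<\infty,\qquad \sup_{s\le T}\|X(s)\|_{\gamma'}<\infty\qquad\text{a.s.}
\end{equation}
Collisions are allowed.

We show that for every $\beta>0$ there is a unique strong solution from each admissible configuration, and that the point process $\sine_\beta$ of intensity one is invariant (Propositions~\ref{p:unique}, \ref{p:exist} and~\ref{p:stat}). The \emph{stationary system} is the solution started from $\sine_\beta$ and labelled so that $X_0(0)\le0<X_1(0)$. At $\beta=2$ it is the process of~\cite{OS}; see Remark~\ref{r:same}. Throughout,
$$
\sigma^2=\frac1{\beta\pi^2},\qquad b=\frac\beta2,\qquad c=\pi b,\qquad P_v(u)=\frac{v}{\pi(u^2+v^2)}.
$$

\begin{thm}[CLT and scaling limits]\label{t:stat}
Let $\beta>0$, and let $\Delta(t)=X_0(t)-X_0(0)$ in the stationary system.
\begin{enumerate}
\item There are $\lambda_0,\kappa>0$ and an analytic function $\Psi_\beta$ such that, uniformly for complex $|\lambda|<\lambda_0$,
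$$
\E e^{\lambda\Delta(t)}=t^{\sigma^2\lambda^2}\bigl(\Psi_\beta(\lambda)+O(t^{-\kappa})\bigr),\qquad t\to\infty.
$$
Consequently $\Var\,\Delta(t)=2\sigma^2\log t+v_\beta+O(t^{-\kappa})$ for a constant $v_\beta$, every other cumulant of $\Delta(t)$ converges, and the Kolmogorov distance between $\Delta(t)/\sqrt{2\sigma^2\log t}$ and $\mathcal N(0,1)$ is $O(1/\sqrt{\log t})$.
\item As $T\to\infty$, the finite-dimensional distributions of $\bigl(\Delta(Tu)/\sqrt{2\sigma^2\log T}\bigr)_{u>0}$ converge to those of the centred Gaussian field with covariance $\frac12+\frac12\1_{\{u=v\}}$.
\item For $\varphi\in C_c(0,\infty)$ with $\int\varphi=0$, as $T\to\infty$,
$$
\int\varphi(u)\Delta(Tu)\dd u\ \Longrightarrow\
\mathcal N\Bigl(0,\ \sigma^2\iint\varphi(u)\varphi(v)\log\frac1{|u-v|}\dd u\dd v\Bigr).
$$
\item Almost surely, $\max_{s\le t}\Delta(s)/\log t\to\sqrt2\,\sigma$ as $t\to\infty$.
\end{enumerate}
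\end{thm}

At $\beta=2$, the CLT in (1) and the limit (2) are the main theorems of~\cite{OS}. Part (3) recovers the correlations that the normalisation in (2) erases. Its limit is fractional Brownian motion of Hurst index zero, understood as a random distribution; compare~\cite{FKS}. We do not identify $\Psi_\beta$ or $v_\beta$.

Theorem~\ref{t:stat} follows from an expansion that does not require equilibrium. Define the Gaussian process
$$
G(t)=\sum_{k\in\Z}\int_0^tP_{1+c(t-r)}(k)\dd B_k(r),
$$
and extend the Brownian motions to negative times.

\begin{thm}[Gaussian expansion]\label{t:exp}
Let $\beta>0$ and $\frac14\le\gamma<1$. Let $X$ be the solution from a deterministic configuration with $K=\|X(0)\|_\gamma<\infty$. The constants $C,\kappa>0$ below depend only on $\beta,\gamma$ and $p$.
\begin{enumerate}
\item For all $t\ge0$ and $r\ge CK^{1/(1-\gamma)}$,
$$
\P\Bigl(\sup_{(t-1)_+\le s\le t}|X_0(s)-\E X_0(t)-G(t)|>r\Bigr)\le C\exp\Bigl(-\frac{r^2}{C\log r}\Bigr).
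$$
\item There is a centred stationary process $\cC$, depending only on $\beta$ and the Brownian motions, such that for all $t\ge1$ and $p<\infty$,
$$
\bigl\|X_0(t)-\E X_0(t)-G(t)-\cC(t)\bigr\|_{L^p}\le CK^Ct^{-\kappa}.
$$
For $\ell\ge1$, the variable $\cC(t)$ is within $C\ell^{-\kappa}$ in $L^p$ of a function of the Brownian increments on $[t-\ell,t]$.
\item If $\gamma<\frac12$ and $h_0$ is the function $h$ of $X(0)$, then $\bigl|\E X_0(t)+\int P_{1+ct}(u)h_0(u)\dd u\bigr|\le CK^Ct^{-\kappa}$ for $t\ge1$.
\end{enumerate}
\end{thm}

The condition $\gamma\ge\frac14$ is no restriction, since $\|\bx\|_\gamma$ decreases in $\gamma$. The corrector $\cC$ is not zero (Remark~\ref{r:opt}), so an error of order one in (1) is optimal.

\begin{cor}[Deterministic initial configurations]\label{c:det}
In Theorem~\ref{t:exp}, put $\bar\Delta(t)=X_0(t)-\E X_0(t)$. Then Theorem~\ref{t:stat} holds for $\bar\Delta$ with the following changes. In {\rm(1)} and {\rm(2)}, $\sigma^2$ is replaced by $\sigma^2/2$. The analytic function in {\rm(1)} changes, but it does not depend on $X(0)$. The covariance in {\rm(2)} is $\1_{\{u=v\}}$. The kernel in {\rm(3)} is $\log\frac{u+v}{|u-v|}$, and the condition $\int\varphi=0$ is not needed.
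\end{cor}

Thus, in equilibrium, half of the leading variance and all of the off-diagonal covariance $\frac12$ come from the initial configuration.

\smallskip
\paragraph{\bf Ideas of the proofs.}
We extend the label function $I$ harmonically to the upper half-plane. Its gradient is the Stieltjes transform, which solves a stochastic complex Burgers equation (Section~\ref{s:height}). We follow the extended label along a line that descends from height about $ct$ to height of order one. The noise collected on the way is $G(t)$, and the nonlinear terms are integrable in the height. The tagged particle wanders a distance $\sqrt{\log t}$, so a fixed line would miss it. We therefore recentre the line at dyadic times, using the noise already collected. This is what makes the error bounded (Section~\ref{s:gauss}).

To identify the bounded error, we compare two solutions driven by the same noise. Their maximum is a subsolution with an explicit defect. This gives uniqueness (Section~\ref{s:wp}), and it forces the two solutions to merge at a polynomial rate (Section~\ref{s:mem}). The corrector is then constructed by restarting the system from the lattice in the distant past. Section~\ref{s:lim} deduces the limit theorems.

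\smallskip
\paragraph{\bf Further literature}
The equation \eqref{e:SDE} was solved by H.~Osada~\cite{Osada} for $\beta=1,2,4$, and by Tsai~\cite{Tsai} for $\beta\ge1$ and regular initial data. Assiotis and Li~\cite{AL} extended Tsai's approximation theory, derived the Burgers equation of the infinite system for $\beta\ge1$, and proved relaxation to the sine process for $\beta=2$. Equilibrium dynamics for all $\beta>0$ were constructed by Suzuki~\cite{Suzuki}, and their labelled equations are treated by S.~Osada~\cite{SOsada}. We include a construction because we need strong solutions from deterministic data when $\beta<1$.

Several of our tools come from finite systems. Local laws along random characteristics are due to Huang and Landon~\cite{HL} and von Soosten and Warzel~\cite{SW}. Coupling by the same noise underlies the homogenisation theory of~\cite{BEYY,LSY,Bourgade}, which was applied to single eigenvalues in~\cite{LS}. Comparison principles for the counting function appear in~\cite{BDLL}. Our treatment of collisions follows C\'epa and L\'epingle~\cite{CL97,CL01}. For the log-correlated space-time field of unitary Brownian motion, see Bourgade and Falconet~\cite{BF}.

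\subsection*{Notation}
The positive constants $C$ and $\kappa$ may change from line to line. We write $Z=\cO(\ell^{-\kappa})$ if for each $p<\infty$ there are $C,\kappa$ with $\|Z\|_{L^p}\le C\ell^{-\kappa}$. For $v,v'\ge1$ and $r\ge0$,
\begin{equation}\label{e:K}
\sum_kP_v(k)P_{v'}(k)=\frac{1+O(e^{-\pi(v\wedge v')})}{\pi(v+v')},\qquad
\sum_k|P_{v+r}(k-j)-P_v(k)|^2\le C\min\Bigl\{\frac1v,\frac{r^2+j^2}{v^3}\Bigr\}.
\end{equation}
The first formula is Parseval's identity, because $(1-(-1)^ke^{-\pi v})P_v(k)$ is the $k$th Fourier coefficient of $e^{-v|\cdot|}$ on $[-\pi,\pi]$. The second follows by differentiating $P$. Since $\sigma^2=1/(2\pi c)$, we obtain
\begin{equation}\label{e:covG}
\E[G(s)G(t)]=\sigma^2\log\frac{2+c(s+t)}{2+c|t-s|}+O\Bigl(\frac1{1+|t-s|}\Bigr).
\end{equation}

\section{The smoothed label and its evolution}\label{s:height}

\subsection{Harmonic extension of the label}
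For admissible $\bx$ and $z=u+\ii v$ with $v>0$, set
$$
m(z)=\lim_{n\to\infty}\sum_{|j|\le n}\frac1{x_j-z},\qquad
\Lambda(z)=\lim_{n\to\infty}\frac1\pi\sum_{|j|\le n}\arctan\frac{u-x_j}{v}.
$$
Write $w=m-\ii\pi$ and $H=\Lambda-u$. Summation by parts gives
\begin{equation}\label{e:wH}
w(z)=\int\frac{h(x)}{(x-z)^2}\dd x,\qquad H(z)=\int P_v(x-u)h(x)\dd x,\qquad
\dd\Lambda=\frac1\pi\Im(m\dd z),\qquad \dd H=\frac1\pi\Im(w\dd z).
\end{equation}
A subscript $t$ indicates that a function is computed for $X(t)$.

\begin{lem}\label{l:static}
Let $z=u+\ii v$ and $\tilde z=\tilde u+\ii\tilde v$ lie in the upper half-plane.
\begin{enumerate}
\item If $|h(x)|\le L(R+|x|)^\gamma$ for all $x$, then $|H(z)|+v|w(z)|+v^2|w'(z)|\le CL(R+|z|)^\gamma$.
\item $|\Lambda(z)-I(u)-\frac12|\le Cv|m(z)|$.
\item $\sum_j|x_j-z|^{-4}\le v^{-3}\Im m(z)$, $\ |m''(z)|\le2v^{-2}\Im m(z)$, and
$$|m(z)-m(\tilde z)|\le|z-\tilde z|\Bigl(\frac{\Im m(z)}{v}\,\frac{\Im m(\tilde z)}{\tilde v}\Bigr)^{1/2}.$$
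\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{e:wH}. For (2), take $\operatorname{sgn}0=1$ and sum the bound
$$
\Bigl|\frac1\pi\arctan s-\frac12\operatorname{sgn}s+\frac{s}{\pi(1+s^2)}\Bigr|\le\frac C{1+s^2}
$$
over $s=(u-x_j)/v$. Part (3) follows from $\Im m(z)=v\sum_j|x_j-z|^{-2}$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{It\^o's formula}

\begin{lem}\label{l:ito}
For every solution and every $z=u+\ii v$,
\begin{align}
\dd m_t(z)&=-\sum_j\frac{\dd B_j}{(X_j-z)^2}+\Bigl[b\,m_tm_t'+\frac{1-b}2m_t''\Bigr](z)\dd t,\label{e:dm}\\
\dd\Lambda_t(z)&=-\sum_jP_v(X_j-u)\dd B_j+\frac1{2\pi}\Im\bigl[b\,m_t^2+(1-b)m_t'\bigr](z)\dd t.\label{e:dL}
\end{align}
If the drift $F_j$ is replaced by $F_j-q_j$ with $q_j\ge0$ locally integrable, then $\sum_jP_v(X_j-u)q_j\dd t$ is added to \eqref{e:dL}.
\end{lem}

\begin{proof}
For smooth $f$, put
$$
Q_t(f)=\lim_{n\to\infty}\sum_{|j|,|k|\le n}\frac{f(X_j)-f(X_k)}{X_j-X_k},
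$$
with the quotient read as $f'(X_j)$ when $X_j=X_k$. If $f$ has compact support and primitive $\tilde f$, then $\int f(h_t-h_0)=-\sum_j[\tilde f(X_j(t))-\tilde f(X_j(0))]$. This sum involves finitely many particles on a bounded time interval. It\^o's formula and symmetrisation give
\begin{equation}\label{e:weak}
\dd\int fh_t=-\sum_jf(X_j)\dd B_j-\frac12\Bigl[bQ_t(f)+(1-b)\sum_jf'(X_j)\Bigr]\dd t.
\end{equation}

We extend \eqref{e:weak} to functions with $f(x)=O(x^{-2})$ and $f'(x)=O(|x|^{-3})$. By \eqref{e:class} and stopping, we may assume that a norm of $X(t)$ is bounded. Write $f=f\chi(\cdot/R)+g$, where $\chi$ is a smooth cut-off that decreases away from the origin. Then $|g(x)|\le C(R+|x|)^{-2}$ and $|g'(x)|\le C(R+|x|)^{-3}$. The linear terms converge as $R\to\infty$, so it suffices to show that $Q_t(g)=O(1/R)$.

Call $j,k$ close if $|X_j-X_k|\le R+\frac14(|X_j|+|X_k|)$. There are $O(R+|X_j|)$ labels close to $j$, so the close pairs contribute at most $C\sum_j(R+|X_j|)^{-2}\le C/R$. The other pairs contribute $2\sum_jg(X_j)\sum_k(X_j-X_k)^{-1}$, where $k$ is not close to $j$. The inner sum is bounded: the labels $|k|\le C(R+|j|)$ give $O(1)$, and so do the others after pairing $k$ with $-k$. Hence these pairs also contribute $O(1/R)$.

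Finally, $Q_t((\cdot-z)^{-1})=-m_t(z)^2$ and $Q_t((\cdot-z)^{-2})=-2m_t(z)m_t'(z)$. Taking $f=(\cdot-z)^{-2}$ and $f=\pi^{-1}\Im(\cdot-z)^{-1}$ proves the two formulas. The term containing $q_j$ passes to the limit by monotone convergence.
\end{proof}

When $z$ moves along an adapted, absolutely continuous curve, the usual chain-rule term is added to these formulas.

\section{Gaussian approximation for the tagged particle}\label{s:gauss}

Fix $\gamma\in[\frac14,1)$ and put $\delta=(1-\gamma)/10$, so that $\delta<\gamma$. A parameter $A\ge1$ measures the size of the deviations that we allow. For $0<a<1$ set
$$
L_a(\rho)=A(\rho/A)^a .
$$
This function is increasing, and $L_a(\rho)/\rho$ is decreasing.

\subsection{Characteristics}
A \emph{characteristic} is a solution of $\dot z_s=-b\,m_s(z_s)$ in the upper half-plane. Its height $\Im z_s$ decreases with time.

\begin{lem}\label{l:char}
Let $s_0\ge0$ and $R\ge A\vee4$, and let $u$ be real and $\cF_{s_0}$-measurable. With probability at least $1-C\exp(-L_\delta(R)^2/C)$, every characteristic $(z_s)_{s_0\le s\le s_1}$ along which $\Im z_s\ge2$ and $|m_s(z_s)|\le5$ satisfies
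$$
|m_{s_1}(z_{s_1})-m_{s_0}(z_{s_0})|\le C\,\frac{L_\delta(R+|z_{s_0}-u|)}{\Im z_{s_1}} .
$$
\end{lem}

\begin{proof}
\noindent\emph{Step 1: a grid of characteristics.}
Let $\tilde z_s$ start from an $\cF_{s_0}$-measurable point, and put $\tilde v_s=\Im\tilde z_s$. By \eqref{e:dm},
$$
\dd\bigl[m_s(\tilde z_s)\bigr]=-\sum_j\frac{\dd B_j}{(X_j-\tilde z_s)^2}+\frac{1-b}2m_s''(\tilde z_s)\dd s,\qquad
\dd\tilde v_s=-b\Im m_s(\tilde z_s)\dd s .
$$
Use Lemma~\ref{l:static}(3) and change variables from $s$ to $\tilde v_s$. Until the height reaches a level $v$, the quadratic variation is at most $C/v^2$ and the total drift is at most $C/v$.

For each integer $n\ge R$, take as starting points the $O(n^6)$ points of $u+n^{-2}(\Z+\ii\Z)$ that lie within distance $n$ of $u$ and have height at least one. Apply the exponential martingale inequality at each dyadic level $v\in[1,n]$. Outside an event of probability
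$$
\sum_{n\ge R}Cn^7e^{-L_\delta(n)^2/C}\le Ce^{-L_\delta(R)^2/C},
$$
every characteristic of the $n$th grid satisfies $|m_s(\tilde z_s)-m_{s_0}(\tilde z_{s_0})|\le CL_\delta(n)/\tilde v_s$ while $\tilde v_s\ge1$. Here we used $L_\delta(n)\ge n^\delta$.

\smallskip
\noindent\emph{Step 2: arbitrary characteristics.}
Given $z_s$ with height $v_s$, put $n=\lceil R+|z_{s_0}-u|\rceil$ and choose a point of the $n$th grid within $n^{-2}$ of $z_{s_0}$. By Lemma~\ref{l:static}(3),
$$
\frac{\dd}{\dd s}\log|z_s-\tilde z_s|\le\frac b2\Bigl(\frac{\Im m_s(z_s)}{v_s}+\frac{\Im m_s(\tilde z_s)}{\tilde v_s}\Bigr)=-\frac12\frac{\dd}{\dd s}\log(v_s\tilde v_s).
$$
Thus $|z_s-\tilde z_s|\sqrt{v_s\tilde v_s}$ decreases, and $|z_s-\tilde z_s|\le1/n$ up to time $s_1$. Harnack's inequality gives $\Im m_s(\tilde z_s)\le C$. Hence $|m_s(z_s)-m_s(\tilde z_s)|\le C/v_s$ by Lemma~\ref{l:static}(3), and Step~1 completes the proof.
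\end{proof}

\subsection{Following the label along a line}
Let $M$ be a large constant depending only on $\beta$ and $\gamma$. The constants $C$ in this subsection do not depend on $M$. Given $t\ge0$ and a final height $\eta\ge MA$, put
$$
y(s)=\eta+c(t-s),\qquad Y=y(0),\qquad \epsilon=L_\gamma(Y)/Y\le M^{\gamma-1}.
$$
Assume that $X(0)$ is deterministic and that
\begin{equation}\label{e:H}
|h_0(u)|\le L_\gamma(Y+|u|)\qquad\text{for all }u.
\end{equation}
This holds whenever $A^{1-\gamma}\ge\|X(0)\|_\gamma$. By Lemma~\ref{l:static}(1),
\begin{equation}\label{e:init}
|H_0(z)|+Y|w_0(z)|+Y^2|w_0'(z)|\le C\epsilon Y\qquad\text{when }|z|\asymp\Im z\asymp Y .
\end{equation}
Hence the map
\begin{equation}\label{e:fix}
z\longmapsto-H_0(z)+\frac{bt}{2\pi}\Im\bigl(m_0(z)^2\bigr)+\ii\bigl(\eta+bt\Im m_0(z)\bigr)
\end{equation}
sends the disc $|z-\ii Y|\le Y/2$ into the disc $|z-\ii Y|\le C\epsilon Y$, and has Lipschitz constant at most $C\epsilon$. Let $\omega$ be its fixed point. Put $\mu=m_0(\omega)$ and $\bar z_s=\omega-bs\mu$. Then
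\begin{equation}\label{e:line}
\Lambda_0(\omega)=\frac{bt}{2\pi}\Im(\mu^2),\qquad \Im\bar z_s=y(s)(1+O(\epsilon)),\qquad \bar z_t=D+\ii\eta,
\end{equation}
where
\begin{equation}\label{e:D}
D=-H_0(\omega)+\frac{bt}\pi\Re w_0(\omega)\Im w_0(\omega)=-H_0(\ii Y)+O(\epsilon^2Y).
\end{equation}
The number $D$ is the deterministic prediction for $X_0(t)$. The random correction is the martingale
$$
\Gamma(s)=\sum_j\int_0^sP_{y(r)}(j)\dd B_j(r),\qquad 0\le s\le t.
$$

\begin{prop}\label{p:main}
Put $a=D+\Gamma(t)$. With probability at least $1-Ce^{-A^2/C}$, the following hold.
\begin{enumerate}
\item $|\Lambda_t(a+\ii\eta)|\le CA(\eta/A)^{-\delta}$, and $|w_t|\le1$ within distance one of $a+\ii\eta$.
\item For all $s\le t$, $u\in\R$ and $j\in\Z$,
$$
|h_s(u)+a|\le CL_{\gamma+\delta}(y(s)+|u-a|),\qquad |X_j(s)-j-a|\le CL_{\gamma+\delta}(y(s)+|j|).
$$
\end{enumerate}
\end{prop}

\begin{proof}
\noindent\emph{Step 1: recentring at dyadic times.}
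Define $t=t_0>t_1>\dots>t_n=0$ by $y(t_k)=\min\{2^k\eta,Y\}$. Let $[s]$ be the largest $t_k$ not exceeding $s$, and set
$$
\zeta_s=\bar z_s+\Gamma([s]),\qquad u_s=\Re\zeta_s .
$$
The increment of $\Gamma$ on $[t_k,t_{k-1}]$ has bounded variance. Moreover $\sum_ke^{-L_\delta(y(t_k))^2/C}\le Ce^{-A^2/C}$. We may therefore assume, for every $k\ge1$, that
\begin{equation}\label{e:Gam}
\sup_{t_k\le s\le t_{k-1}}|\Gamma(s)-\Gamma(t_k)|\le L_\delta(y(t_k)),
\end{equation}
and that Lemma~\ref{l:char} holds with $s_0=t_k$, $R=y(t_k)$ and $u=u_{t_k}$. Since $|\Re\mu|\le C\epsilon$, it follows that
\begin{equation}\label{e:centre}
|\zeta_s-\bar z_s|\le CL_\delta(Y),\qquad |u_s-u_r|\le CL_\gamma(y(r))\quad\text{for }r\le s.
\end{equation}

\smallskip
\noindent\emph{Step 2: a local law.}
Put $\rho(s,z)=y(s)+|z-u_s|$. We claim that there is a constant $M_0\ge2$, independent of $M$, such that
\begin{equation}\label{e:LL}
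|w_s(z)|\le\min\Bigl\{1,\ C\frac{L_\gamma(\rho(s,z))}{\Im z}\Bigr\}\qquad\text{whenever }\Im z\ge M_0L_\gamma(\rho(s,z)).
\end{equation}
Fix such a point. Write $\rho=\rho(s,z)$ and $v=\Im z\le\rho$, and let $(z_r)_{0\le r\le s}$ be the characteristic with $z_s=z$. Suppose first that
\begin{equation}\label{e:boot}
|w_r(z_r)|\le1\qquad\text{for all }r\le s.
\end{equation}
By \eqref{e:centre}, we then have
\begin{equation}\label{e:geom}
\Im z_r\ge v+b(s-r),\qquad \rho(r,z_r)\le C(\rho+s-r).
\end{equation}
Applying Lemma~\ref{l:char} on each interval $[t_k,t_{k-1}\wedge s]$ gives
$$
|m_s(z)-m_0(z_0)|\le C\sum_{k:\,t_k<s}\frac{L_\delta(\rho+y(t_k))}{v+(s-t_{k-1})_+}.
$$
There are $O(1+\log(\rho/y(s)))$ terms with $y(t_k)\le4\rho$, and each is at most $CL_\delta(\rho)/v$. For the other terms $c(s-t_{k-1})\ge y(t_k)/4$, so their sum is at most $CL_\delta(\rho)/\rho$. Thus
\begin{equation}\label{e:tel}
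|m_s(z)-m_0(z_0)|\le C\frac{L_\delta(\rho)}{v}\Bigl(1+\log\frac{\rho}{y(s)}\Bigr)\le C\frac{L_\gamma(\rho)}{v}.
\end{equation}
By \eqref{e:H}, \eqref{e:geom} and $|u_0|\le Y$, we also have $|w_0(z_0)|\le CL_\gamma(\rho+s)/(v+s)\le CL_\gamma(\rho)/v$. Hence $|w_s(z)|\le CL_\gamma(\rho)/v$.

This argument used only \eqref{e:boot} and $v\ge2$, so it applies to each point $(r,z_r)$. It gives
$$
|w_r(z_r)|\le C\frac{L_\gamma(\rho+s-r)}{v+s-r}\le C\frac{L_\gamma(\rho)}v\le\frac C{M_0}.
$$
Choose $M_0$ so that the last quantity is at most $\frac12$. Then \eqref{e:boot} improves itself. Now move $z$ vertically upwards. It stays in the region of \eqref{e:LL}, and $\sup_{r\le s}|w_r(z_r)|$ varies continuously. This supremum tends to zero as $\Im z\to\infty$, by \eqref{e:class} and Lemma~\ref{l:static}(1). Therefore \eqref{e:boot} holds throughout the region, which proves \eqref{e:LL}.

\smallskip
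\noindent\emph{Step 3: the Stieltjes transform on the line.}
Write $y=y(s)$. For large $M$, the disc $|z-\zeta_s|\le y/2$ lies in the region of \eqref{e:LL}. This proves the second assertion in (1). Cauchy's estimate gives the first of the bounds
\begin{equation}\label{e:online}
|m_s'(\zeta_s)|\le C\frac{L_\gamma(y)}{y^2},\qquad |m_s(\zeta_s)-\mu|\le C\frac{L_\delta(y)}y .
\end{equation}
For the second, take $z=\zeta_s$ in Step~2. Then $\rho(r,z_r)\asymp\Im z_r\asymp y(r)$, so \eqref{e:tel} gives
\begin{equation}\label{e:along}
|m_r(z_r)-m_0(z_0)|\le CL_\delta(y(r))/y(r),\qquad r\le s.
\end{equation}
Integrating, $\zeta_s=z_0-bs\,m_0(z_0)+O(L_\delta(Y))$. By \eqref{e:centre}, also $\zeta_s=\omega-bs\,m_0(\omega)+O(L_\delta(Y))$. On the segment from $z_0$ to $\omega$ we have $bs|m_0'|\le C\epsilon\le\frac12$, by \eqref{e:init}. Hence $|z_0-\omega|\le CL_\delta(Y)$ and $|m_0(z_0)-\mu|\le CL_\delta(Y)/Y$. Together with \eqref{e:along}, this proves \eqref{e:online}.

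\smallskip
\noindent\emph{Step 4: locating the particles.}
Define the right-continuous process
$$
\cR(s)=\Lambda_s(\zeta_s)+\Gamma(s)-\Gamma([s])-\frac{b(t-s)}{2\pi}\Im(\mu^2).
$$
Then $\cR(0)=0$ by \eqref{e:line}, and $\cR(t)=\Lambda_t(a+\ii\eta)$. Consider a time $s$ at which $|\cR(s)|\le A$. Then $|\Lambda_s(\zeta_s)|\le CL_\gamma(y)$.

For $u\in\R$, put $\rho=y+|u-u_s|$ and $v=2M_0L_\gamma(\rho)$, so that $v\le\rho$ for large $M$. Join $\zeta_s$ to $u+\ii v$ through $u_s+\ii\rho$ and $u+\ii\rho$. This path lies in the region of \eqref{e:LL}. Integrating $w_s$ along it gives
$$
|H_s(u+\ii v)-H_s(\zeta_s)|\le CL_\gamma(\rho)\bigl(1+\log(\rho/A)\bigr)\le CL_{\gamma+\delta}(\rho).
$$
By Lemma~\ref{l:static}(2), $|\Lambda_s(u+\ii v)-I_s(u)|\le Cv$. We obtain the first of the bounds
\begin{equation}\label{e:rig}
|I_s(u)-(u-u_s)|\le CL_{\gamma+\delta}(y+|u-u_s|),\qquad |X_j(s)-u_s-j|\le CL_{\gamma+\delta}(y+|j|).
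\end{equation}
The second follows by inverting the monotone function $I_s$. This is possible because $L_{\gamma+\delta}(y)/y=(y/A)^{-9\delta}$ is small. Differentiating the Poisson kernel, and using \eqref{e:line}, we deduce
\begin{equation}\label{e:ker}
\bigl|P_y(j)-P_{\Im\zeta_s}(X_j(s)-u_s)\bigr|\le C(y/A)^{-9\delta}P_y(j).
\end{equation}

\smallskip
\noindent\emph{Step 5: the evolution of $\cR$.}
Between the times $t_k$, formulas \eqref{e:dL} and \eqref{e:wH} give
$$
\dd\cR=\dd N_s+\frac1{2\pi}\Im\bigl[b\,(m_s(\zeta_s)-\mu)^2+(1-b)m_s'(\zeta_s)\bigr]\dd s,
$$
where $\dd N_s=\sum_j[P_{y(s)}(j)-P_{\Im\zeta_s}(X_j(s)-u_s)]\dd B_j$. By \eqref{e:online}, the total drift is at most
$$
C\int_\eta^\infty\bigl[(y/A)^{2\delta-2}+y^{-1}(y/A)^{-10\delta}\bigr]\dd y\le CA(\eta/A)^{-\delta}.
$$
The jump of $\cR$ at $t_{k-1}$ is an increment of $H$ over a horizontal segment of length $|\Gamma(t_{k-1})-\Gamma(t_k)|$. By \eqref{e:Gam} and \eqref{e:LL}, it is at most $CA(y(t_k)/A)^{-9\delta}$. These jumps also sum to at most $CA(\eta/A)^{-\delta}$.

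Outside an event of probability $2e^{-A^2/2}$, we have $|N_s|\le A(\eta/A)^{-\delta}$ as long as $\langle N\rangle_s\le(\eta/A)^{-2\delta}$. Up to the first time at which $|\cR|$ exceeds $A$, the bound \eqref{e:ker} gives
$$
\langle N\rangle_s\le C\int_\eta^\infty(y/A)^{-18\delta}\,\frac{\dd y}y\le(\eta/A)^{-2\delta}.
$$
Up to and including that time, therefore, $|\cR|\le CA(\eta/A)^{-\delta}\le A/2$. So there is no such time. This proves (1). It also shows that \eqref{e:rig} holds for all $s\le t$, which gives (2) by \eqref{e:centre}.
\end{proof}

From now on $M$ is fixed, and constants may depend on it.

\subsection{The bounded error}

\begin{proof}[Proof of Theorem~\ref{t:exp}(1)]
Put $A_0=C_0K^{1/(1-\gamma)}$ with $C_0$ large. For $A\ge A_0$, apply Proposition~\ref{p:main} with $\eta=MA$, and write $D_A$ for the prediction \eqref{e:D}. By \eqref{e:K}, the Gaussian variable $\Gamma(t)-G(t)$ has variance at most $C\log A$. Hence
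$$
\P\Bigl(\sup_{(t-1)_+\le s\le t}|X_0(s)-D_A-G(t)|>CA\Bigr)\le C\exp\Bigl(-\frac{A^2}{C\log A}\Bigr).
$$
The right-hand side is less than $\frac12$. The complementary events for $A$ and $A_0$ therefore intersect, so $|D_A-D_{A_0}|\le CA$. Thus the same bound holds with $D_{A_0}$ in place of $D_A$. Integrating it gives
\begin{equation}\label{e:mean0}
|\E X_0(t)-D_{A_0}|\le CA_0,
\end{equation}
and the assertion follows.
\end{proof}

\section{Comparison, uniqueness and existence}\label{s:wp}

\subsection{The maximum of two solutions}
Let $X$ and $\tilde X$ be solutions driven by the same Brownian motions. Put $Z_j=X_j\vee\tilde X_j$. For $z=u+\ii v$, define
\begin{equation}\label{e:E}
\cE_t(z)=\int P_v(x-u)\bigl(\tilde I_t(x)-I_t(x)\bigr)_+\dd x=\sum_j\int_{\tilde X_j(t)}^{Z_j(t)}P_v(x-u)\dd x .
\end{equation}

\begin{lem}\label{l:comp}
For $v\ge1$, up to a local martingale,
$$
\dd\cE_t(z)\le\frac Cv\Bigl(1+|\tilde m_t(z)|+\frac{\cE_t(z)}v\Bigr)\cE_t(z)\dd t-\sum_jP_v(Z_j-u)q_j\dd t .
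$$
Here all $q_j\ge0$, and
\begin{equation}\label{e:q}
q_j=b\int\frac{(I_t(x)-\tilde I_t(x))_+}{(X_j-x)^2}\dd x\qquad\text{when }X_j>\tilde X_j .
\end{equation}
\end{lem}

\begin{proof}
Each gap of $Z$ is at least the smaller of the corresponding gaps of $X$ and $\tilde X$. Hence $Z$ satisfies \eqref{e:class}. Since $X_j-\tilde X_j$ is absolutely continuous, $Z_j$ has drift $F_j(X)$ when $X_j>\tilde X_j$, and drift $F_j(\tilde X)$ otherwise. In the first case, at times when no two particles of the same system coincide,
$$
F_j(Z)-F_j(X)=b\sum_{k\ne j}\int_{X_k}^{Z_k}\frac{\dd x}{(X_j-x)^2},
$$
which is \eqref{e:q}. The second case is symmetric. Thus $\dd Z_j=\dd B_j+(F_j(Z)-q_j)\dd t$ with $q_j\ge0$.

Now $\cE_t=\tilde\Lambda_t-\Lambda^Z_t$. Subtract the two formulas given by Lemma~\ref{l:ito}. By \eqref{e:wH}, $\tilde m-m^Z=\int(\tilde I-I)_+(x-z)^{-2}\dd x$. Hence $|\tilde m-m^Z|\le\pi\cE/v$ and $|(\tilde m-m^Z)'|\le2\pi\cE/v^2$, which gives the stated bound.
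\end{proof}

\begin{prop}\label{p:unique}
Pathwise uniqueness holds for every $\beta>0$.
\end{prop}

\begin{proof}
If $X(0)=\tilde X(0)$, then $\cE_0(\ii)=0$. Stop when $|\tilde m_t(\ii)|+\cE_t(\ii)$ exceeds a given level. Lemma~\ref{l:comp} and Gronwall's inequality give $\cE_t(\ii)=0$, that is, $X\le\tilde X$. The reverse inequality follows by symmetry.
\end{proof}

\subsection{Periodic approximation}
An \emph{$N$-periodic solution} satisfies \eqref{e:SDE} with $X_{j+N}=X_j+N$ and $B_{j+N}=B_j$, where $B_0,\dots,B_{N-1}$ are independent. This is Dyson's model on a circle of length $N$. By C\'epa and L\'epingle~\cite{CL01}, it has a unique strong solution with locally integrable inverse gaps, for every $\beta>0$ and every initial condition.

Proposition~\ref{p:main} remains valid for periodic solutions when $N\ge Y$. Indeed, independence of the noises was used only in two bounds on quadratic variations. The first says that $\sum_jf_j\dd B_j$ has rate at most $C/y$ when $|f_j|\le P_y(j)$. It persists because $\sum_kP_y(j+kN)\le C/y$ for $y\le N$. The second says that $\sum_j(X_j-z)^{-2}\dd B_j$ has rate at most $C\sum_j|X_j-z|^{-4}$. It persists because
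$$
\Bigl|\sum_k(\zeta+kN)^{-2}\Bigr|=\frac{\pi^2}{N^2|\sin(\pi\zeta/N)|^2}\le\frac{C}{\operatorname{dist}(\zeta,N\Z)^2}.
$$

\begin{prop}\label{p:exist}
Let $X^N$ be $N$-periodic solutions, with $N\to\infty$, such that the norms $\|X^N(0)\|_\gamma$ are tight for some $\gamma<1$. Then a subsequence converges in law, coordinatewise and locally uniformly in time, to a solution. Every admissible configuration is the initial value of a strong solution.
\end{prop}

\begin{proof}
\noindent\emph{Step 1: tightness.}
We may assume $\gamma\ge\frac14$. By Proposition~\ref{p:main}(2), the variables $\sup_{s\le T}\|X^N(s)\|_{\gamma+\delta}$ are tight. For $f\in C_c^\infty(\R)$, the drift and the quadratic variation rate in \eqref{e:weak} are bounded in terms of this norm. Hence the processes $\int fh^N_s$ are tight in $C[0,T]$. The configurations with norm at most a given constant form a compact set, on which countably many of the continuous functionals $\int fh$ separate points. So each coordinate $X_j^N$ is tight as well.

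By Skorokhod's theorem we may assume that, along a subsequence, $(X^N,B^N)\to(X,B)$ almost surely, with bounded norms on each time interval. The $B_j$ are independent Brownian motions in the filtration generated by $(X,B)$.

\smallskip
\noindent\emph{Step 2: the limiting equation.}
Let $\chi\ge0$ be even, continuous, compactly supported and equal to one near zero. Write $F_j=F_j^{\rm far}+\Phi_{j-1}-\Phi_j$, where
$$
\Phi_k(\bx)=b\sum_{j\le k<j'}\frac{\chi(x_{j'}-x_j)}{x_{j'}-x_j}\ \in[0,\infty].
$$
The function $F_j^{\rm far}$ is continuous on configurations of bounded norm. By the equation, $\int_0^t(\Phi_{j-1}-\Phi_j)(X^N)\dd s$ therefore converges locally uniformly for each $j$.

Put $g_k=X_{k+1}-X_k$. Near any given time, some $g_k$ is bounded below, and there $\Phi_k(X^N)\to\Phi_k(X)$ uniformly. It follows that $\int_0^t\Phi_k(X^N)\dd s$ converges locally uniformly for every $k$. By Fatou's lemma, the limit is $\int_0^t\Phi_k(X)\dd s+V_k(t)$, where $V_k$ is continuous and nondecreasing, and increases only when $g_k=0$. In particular \eqref{e:class} holds, and
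$$
\dd X_j=\dd B_j+F_j(X)\dd t+\dd V_{j-1}-\dd V_j .
$$

\smallskip
\noindent\emph{Step 3: the collision terms vanish.}
Since $1/g_k$ is locally integrable, the local time of $g_k$ at zero is
$$
\lim_{\varepsilon\downarrow0}\frac2\varepsilon\int_0^t\1_{\{g_k<\varepsilon\}}\dd s=0 .
$$
As $g_k\ge0$, Tanaka's formula gives $\1_{\{g_k=0\}}\dd g_k=0$. Thus
$$
2\dd V_k=\1_{\{g_k=0\}}(\dd V_{k-1}+\dd V_{k+1})\le\dd V_{k-1}+\dd V_{k+1}.
$$
So the increments of $(V_k)_k$ over any time interval form a nonnegative convex sequence. Given $k$ and a time, there are $k_-<k<k_+$ such that $g_{k_-}$ and $g_{k_+}$ are positive near that time. There the sequence vanishes at $k_\pm$, and hence at $k$. Therefore $V_k=0$, and $X$ is a solution.

\smallskip
\noindent\emph{Step 4: deterministic data.}
Given $\bx$ and $N=2n+1$, project the points $x_j$ with $|j|\le n$ onto $[-N/2,N/2]$ and extend periodically. This does not increase the norm. The preceding steps give a solution from $\bx$. It is strong by Proposition~\ref{p:unique} and the Yamada--Watanabe theorem~\cite{Kurtz}.
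\end{proof}

\section{Loss of memory and the stationary corrector}\label{s:mem}

Let $X^\circ$ be the solution from the lattice $x_j=j$. By uniqueness and reflection symmetry, $\E X_0^\circ(t)=0$. The same symmetry places the fixed point of \eqref{e:fix} on the imaginary axis, so $D=0$ for the lattice.

\subsection{Two solutions merge}

\begin{prop}\label{p:merge}
In the setting of Theorem~\ref{t:exp}, for $t\ge1$ and $p<\infty$,
$$
\|X_0(t)-\E X_0(t)-X_0^\circ(t)\|_{L^p}\le CK^Ct^{-\kappa}.
$$
Moreover, Theorem~\ref{t:exp}(3) holds.
\end{prop}

\begin{proof}
Choose the scales
$$
A=t^\alpha,\qquad \theta=A^{-1/2},\qquad \eta=A^{1+2/\delta},\qquad \ell=\eta^3,\qquad R=\ell^{1/\delta},
$$
where $\alpha>0$ is so small that $RA^2\le t^{1-\gamma}$. If $\gamma<\frac12$, we also require $A^3\le t^{1-2\gamma}$. If $A\le CK^{1/(1-\gamma)}$, both assertions follow from Theorem~\ref{t:exp}(1), \eqref{e:mean0} and \eqref{e:D}, after enlarging $C$. We therefore assume that $A/K^{1/(1-\gamma)}$ is large. Let $X$ and $\tilde X$ be any two solutions with the same noise and with initial norms at most $K$.

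\smallskip
\noindent\emph{Step 1: comparison of smoothed labels.}
For $|j|\le R$ and $s\in[t-\ell,t]$, the relabelled solution $(X_{j+k}-j)_k$ satisfies \eqref{e:H} with final time $s$. Apply Proposition~\ref{p:main} to it, with final height $\eta$. This gives a prediction $D_j(s)$ and a Gaussian variable $\Gamma_j(s)$. The latter is the same for $X$ and $\tilde X$.

By \eqref{e:init}, passing from $(0,t)$ to $(j,s)$ changes the contraction \eqref{e:fix} by $O(R)$, and so moves its fixed point by $O(R)$. The first formula in \eqref{e:D} then gives
$$
|D_j(s)-D_0(t)|\le C\epsilon R\le C/A .
$$
Write $D=D_0(t)$, and let $\tilde D$ be its analogue for $\tilde X$. Translate $X$ by $-D$ and $\tilde X$ by $\theta-\tilde D$. The translates are again solutions, and we keep their names until the end of Step~3.

Put $p_j=j+\Gamma_j(s)$. We have $A(\eta/A)^{-\delta}=1/A$, and $\frac12\le\partial_u\Lambda\le2$ wherever $|w|\le1$. Hence Proposition~\ref{p:main} gives an event $\Omega_s$, with $\P(\Omega_s^c)\le CRe^{-A^2/C}$, on which
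\begin{equation}\label{e:Om}
(\Lambda_s-\tilde\Lambda_s)(p_j+\ii\eta)\ge\frac\theta4,\qquad
|X_j(s)-p_j|+|\tilde X_j(s)-p_j|+|p_j-j|\le C\eta\qquad(|j|\le R).
\end{equation}
By part (2) of that proposition with $j=0$, we may also require that on $\Omega_s$
\begin{equation}\label{e:far}
|h_r(u)|+|\tilde h_r(u)|\le C\eta+CL_{\gamma+\delta}(\ell+|u|)\qquad(t-\ell\le r\le s,\ u\in\R).
\end{equation}

\smallskip
\noindent\emph{Step 2: dissipation.}
Write $\cE_s=\cE_s(\ii\ell)$ and work on $\Omega_s$. Suppose that $|j|\le R$ and $X_j>\tilde X_j$. By \eqref{e:q} and \eqref{e:Om},
$$
q_j\ge\frac1{C\eta}\int P_\eta(x-p_j)\bigl(I_s(x)-\tilde I_s(x)\bigr)_+\dd x\ge\frac{\theta}{C\eta}.
$$
The contribution of this particle to \eqref{e:E} is at most $C\eta P_\ell(X_j)$. By \eqref{e:far}, the particles with $|j|>R$ contribute in total at most
$$
\int_{|x|>R/2}P_\ell(x)|h_s(x)-\tilde h_s(x)|\dd x\le\frac{C\ell}R\bigl(\eta+L_{\gamma+\delta}(R)\bigr)\le\ell^{-6}.
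$$
Consequently, with $\nu=\theta/(C\eta^2)$,
\begin{equation}\label{e:diss}
\sum_jP_\ell(Z_j)q_j\ge2\nu\,(\cE_s-\ell^{-6})\qquad\text{on }\Omega_s .
\end{equation}

\smallskip
\noindent\emph{Step 3: decay.}
Let $\tau$ be the first time after $t-\ell$ at which $\cE_s\ge\ell$ or $|\tilde m_s(\ii\ell)|\ge5$. By \eqref{e:far} and Lemma~\ref{l:static}(1), $\tau>t$ on $\Omega_t$. Before $\tau$, the positive term in Lemma~\ref{l:comp} is at most $C\cE_s/\ell\le\nu\cE_s$. By \eqref{e:diss}, up to a local martingale,
$$
\dd\cE_s\le\bigl(-\nu\cE_s+2\nu\ell^{-6}+2\nu\ell\,\1_{\Omega_s^c}\bigr)\dd s,\qquad t-\ell\le s<\tau .
$$
Multiply by $e^{\nu(s-t)}$ and take expectations. Since $\nu\ell\ge A$, we get
$$
\E[\cE_t;\Omega_t]\le\ell e^{-\nu\ell}+2\ell^{-6}+C\ell Re^{-A^2/C}\le C\ell^{-6}.
$$
On $\Omega_t$, both $X_0(t)$ and $\tilde X_0(t)$ lie in $[-\ell,\ell]$. Hence $(X_0(t)-\tilde X_0(t))_+\le C\ell\cE_t$ there. By Theorem~\ref{t:exp}(1) and \eqref{e:Om}, both variables have $L^2$ norm at most $C\eta$, so $\Omega_t^c$ contributes a negligible amount. Thus $\E(X_0(t)-\tilde X_0(t))_+\le\theta$.

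\smallskip
\noindent\emph{Step 4: conclusion.}
Undo the translations, and repeat the argument with the two solutions interchanged. This gives
$$
\E\bigl|(X_0(t)-D)-(\tilde X_0(t)-\tilde D)\bigr|\le4\theta .
$$
Take $\tilde X=X^\circ$. Then $|\E X_0(t)-D|\le4\theta$, and the first assertion holds for $p=1$. For other $p$, interpolate with the $L^{2p}$ bound $CK^{1/(1-\gamma)}$ given by Theorem~\ref{t:exp}(1).

If $\gamma<\frac12$, then $\epsilon^2Y\le CA^2t^{2\gamma-1}\le C/A$. Also $|H_0(\ii Y)-H_0(\ii(1+ct))|\le C\epsilon\eta\le C/A$. So \eqref{e:D} proves Theorem~\ref{t:exp}(3).
\end{proof}

\subsection{Construction of the corrector}
Let $j+U_j^\ell(t)$ be the position at time $t$ of particle $j$ in the solution started from the lattice at time $t-\ell$. Put
$$
W_j^\ell(t)=\sum_k\int_{t-\ell}^tP_{1+c(t-r)}(k-j)\dd B_k(r),\qquad \cC_j^\ell(t)=U_j^\ell(t)-W_j^\ell(t).
$$
These are stationary in $(j,t)$ and depend only on the Brownian increments on $[t-\ell,t]$. We omit the index $j$ when it is zero. The variable $\cC^\ell(t)$ has the law of $X_0^\circ(\ell)-G(\ell)$. It is centred, and by Theorem~\ref{t:exp}(1) each of its exponential moments is bounded uniformly in $\ell$.

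\begin{lem}\label{l:cauchy}
Uniformly for $1\le\ell\le T$, we have $\cC^T(t)-\cC^\ell(t)=\cO(\ell^{-\kappa})$.
\end{lem}

\begin{proof}
We may take $t=T$ and $\ell$ large. Put $s=T-\ell$, $\eta=1+c\ell$ and $g=W^T(T)-W^\ell(T)$. Then $g$ is the Gaussian variable of Proposition~\ref{p:main} for the final time $s$ and the final height $\eta$. We apply that proposition to $X^\circ$ twice, with $\gamma=\frac14$, so that $\gamma+\delta<\frac13$.

First take the final height $MA$, with $A\ge1$ arbitrary, and let $g_A$ be the corresponding Gaussian variable. Part (2) shows that the norm $K'=\|X^\circ(s)-g\|_{1/3}$ is at most $C(A+|g-g_A|)$, outside an event of probability $Ce^{-A^2/C}$. By \eqref{e:K}, $\Var(g-g_A)\le C\log(\ell+A)$. Hence $\|K'\|_{L^p}\le C\sqrt{\log\ell}$ for every $p$.

Next take the final height $\eta$ and $A=\eta^{\delta/4}$. Part (1) gives $|\Lambda_s^\circ(g+\ii\eta)|\le C\eta^{-\delta/2}$, outside an event of probability $Ce^{-A^2/C}$. On that event we use the bound $CK'\eta^{1/3}$ from Lemma~\ref{l:static}(1). Thus $\Lambda_s^\circ(g+\ii\eta)=\cO(\ell^{-\kappa})$.

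Condition on $\cF_s$ and apply Proposition~\ref{p:merge}, with $\gamma=\frac13$, to the solution $X^\circ(s+\cdot)-g$. For its initial configuration, $H(\ii\eta)$ equals $\Lambda_s^\circ(g+\ii\eta)$. Averaging over $\cF_s$ gives
$$
U^T(T)-g=-\Lambda_s^\circ(g+\ii\eta)+U^\ell(T)+\cO(\ell^{-\kappa})=U^\ell(T)+\cO(\ell^{-\kappa}).
$$
This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exp}(2)]
By Lemma~\ref{l:cauchy}, the limit $\cC_j(t)=\lim_{\ell\to\infty}\cC_j^\ell(t)$ exists in every $L^p$, and
\begin{equation}\label{e:loc}
\cC_j(t)-\cC_j^\ell(t)=\cO(\ell^{-\kappa}).
\end{equation}
The limit is stationary and centred, and has all exponential moments. It is continuous in $L^p$, being a fixed functional of the shifted noise, so we may choose a measurable version. Since $X_0^\circ(t)=G(t)+\cC^t(t)$, the theorem follows from \eqref{e:loc} and Proposition~\ref{p:merge}.
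\end{proof}

\section{Scaling limits for the tagged particle}\label{s:lim}

\subsection{A representation of the stationary system}
For $t\ge0$, define
$$
\mathsf G_j(t)=\lim_{T\to\infty}\bigl[W_j^{T+t}(t)-W_0^T(0)\bigr],\qquad
\mathsf X_j(t)=j+\mathsf G_j(t)+\cC_j(t)-\cC_0(0),\qquad \mathsf g=\mathsf X_1(0).
$$
The limit exists in $L^2$ by \eqref{e:K}. The same formulas show that $\Var\,\mathsf G_j(0)\le C\log(2+|j|)$, and that the Gaussian process $\mathsf G=\mathsf G_0$ has stationary increments with
\begin{equation}\label{e:varG}
\Var\,\mathsf G(t)=2\sigma^2\log t+\mathrm{const}+o(1),\qquad t\to\infty .
\end{equation}

\begin{prop}\label{p:stat}
The point process $\sine_\beta$ is invariant for \eqref{e:SDE}. The stationary system has the finite-dimensional distributions of $\mathsf X_j(t)-\upsilon\mathsf g$ under the probability measure $\mathsf g\dd\P$, where $\upsilon$ is an independent uniform variable on $[0,1]$.
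\end{prop}

\begin{proof}
\noindent\emph{Step 1: the periodic equilibrium.}
The $N$-periodic system is the gradient diffusion that is reversible for the circular $\beta$-ensemble, whose density is proportional to $\prod_{0\le j<k<N}|\sin(\pi(x_k-x_j)/N)|^\beta$. Let $\P_N$ be its law started from this ensemble, labelled so that $X_0(0)\le0<X_1(0)$. Let $\P_N^0$ be its law when $X_0(0)=0$ and the gaps have their invariant distribution. Then $\P_N$ is obtained from $\P_N^0$ by weighting with $X_1(0)$ and translating by $-\upsilon X_1(0)$. Conversely,
\begin{equation}\label{e:palm}
\E_N^0[f(X(0))]=\E_N\sum_{j:\,0\le X_j(0)<1}f\bigl(X_{j+\cdot}(0)-X_j(0)\bigr).
\end{equation}

We use two known facts. The circular ensemble, scaled to intensity one, converges to $\sine_\beta$~\cite{KS}. The number of its points in an arc of length $L$ has variance at most $C\log(2+L)$, uniformly in $N$~\cite[Theorem~1]{NV}. Apply Chebyshev's inequality at the points $\pm k^{5/3}$ and use the monotonicity of $I$. This gives $\P_N(\|X(0)\|_{2/5}>r)\le C/r^2$. By \eqref{e:palm} and the Cauchy--Schwarz inequality, the same norm is tight under $\P_N^0$.

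By Proposition~\ref{p:exist}, a subsequence of $\P_N^0$ converges to the law $\P^0$ of a solution. Under $\P^0$, we have $\|X(0)\|_{2/5}<\infty$, and the law of $(X_j(T+t)-X_0(T))_{j,t}$ does not depend on $T$. Tightness of $X_1(0)-X_0(0)$ under $\P_N$ is uniform integrability of the weight under $\P_N^0$. So the weighting passes to the limit. The weighted and translated version of $\P^0$ is thus a solution whose point process is $\sine_\beta$ at every time. By uniqueness, it is the stationary system.

\smallskip
\noindent\emph{Step 2: identification of $\P^0$.}
Condition on $X(0)$ and apply Theorem~\ref{t:exp}(2) and (3) to each label. As $T\to\infty$,
$$
X_j(T+t)=j-H_0\bigl(j+\ii(1+c(T+t))\bigr)+W_j^{T+t}(T+t)+\cC_j(T+t)+o(1)
$$
in probability. Subtract the same formula for $X_0(T)$. The terms containing $H_0$ cancel in the limit, by Lemma~\ref{l:static}(1). After shifting time by $T$, the remaining terms converge to $\mathsf X_j(t)$. Since the law of $(X_j(T+t)-X_0(T))_{j,t}$ does not depend on $T$, the finite-dimensional distributions of $\P^0$ are those of $\mathsf X$.
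\end{proof}

The representation gives $\|X_j(0)-j\|_{L^p}\le C\sqrt{\log(2+|j|)}$ in the stationary system. Since $I(u)\ge j$ exactly when $x_j\le u$, it follows that
\begin{equation}\label{e:hmom}
\|h_0(u)\|_{L^p}\le C\sqrt{\log(2+|u|)}\qquad\text{for every }p<\infty .
\end{equation}
In particular, $\|X(0)\|_{1/4}$ has all moments.

\begin{rem}\label{r:same}
The second condition in \eqref{e:class} is automatic for an ordered, locally finite system that satisfies \eqref{e:SDE}, has locally integrable inverse gaps, and has law $\sine_\beta$ at each time. Indeed, \eqref{e:weak} still holds for $f\in C_c^\infty(\R)$. For the translates $f(\cdot-n)$, its drift and quadratic variation rate are bounded by a power of the norm of a $\sine_\beta$ configuration. Hence $\sup_{s\le T}|\int f(\cdot-n)(h_s-h_0)|$ has moments bounded in $n$. Take $f\ge0$ with $\int f=1$. The Borel--Cantelli lemma and the monotonicity of $I_s$ give $\sup_{s\le T}\|X(s)\|_{1/4}<\infty$. So the process of~\cite{OS} is our stationary system at $\beta=2$.
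\end{rem}

\begin{rem}\label{r:opt}
The gap $\mathsf g=1+\mathsf G_1(0)+\cC_1(0)-\cC_0(0)$ is nonnegative, whereas $\mathsf G_1(0)$ is a nondegenerate Gaussian variable. Hence the corrector is not zero.
\end{rem}

\subsection{Proofs of the limit theorems}

\begin{proof}[Proof of Theorem~\ref{t:stat}]
For parts (1)--(3), Proposition~\ref{p:stat} allows us to take
$$
\Delta(t)=\mathsf G(t)+\cC(t)-\cC(0)\qquad\text{under }\mathsf g\dd\P .
$$
By \eqref{e:K} and \eqref{e:loc}, the weight satisfies $\mathsf g=\mathsf g^\ell+\cO(\ell^{-\kappa})$, where $\mathsf g^\ell=1+U_1^\ell(0)-U_0^\ell(0)$ depends only on the noise in $[-\ell,0]$.

\smallskip
\noindent\emph{Step 1: the moment generating function.}
Let $\ell$ be large and $\ell^2\le t\le\ell^4$. Let $V$ be the part of the Wiener integral $\mathsf G(t)$ that comes from times outside $[-\ell,0]\cup[t-\ell,t]$. By \eqref{e:K},
$$
\Var\,V=2\sigma^2\log\frac t{2\ell}+O(1/\ell),\qquad
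\Var\bigl(\mathsf G(t)-V-W^\ell(t)+W^\ell(0)\bigr)\le C\ell/t\le C/\ell .
$$
With \eqref{e:loc}, this gives
\begin{equation}\label{e:split}
\Delta(t)=U^\ell(t)-U^\ell(0)+V+\cO(\ell^{-\kappa}).
\end{equation}
Under $\P$, the three objects $U^\ell(t)$, $(U^\ell(0),\mathsf g^\ell)$ and $V$ are independent.

Both $\Delta(t)$ and its approximation in \eqref{e:split} are sums of a Gaussian variable of variance $O(\log\ell)$ and of terms with bounded exponential moments. For $|\lambda|\le1$, H\"older's inequality therefore gives
$$
t^{-\sigma^2\lambda^2}\E\bigl[\mathsf g\,e^{\lambda\Delta(t)}\bigr]
=(2\ell)^{-\sigma^2\lambda^2}\,\E\bigl[e^{\lambda U^\ell(0)}\bigr]\,\E\bigl[\mathsf g^\ell e^{-\lambda U^\ell(0)}\bigr]
+O\bigl(\ell^{-\kappa+C|\lambda|^2}\bigr).
$$
The main term does not depend on $t$. For $|\lambda|<\lambda_0$ with $\lambda_0$ small, the left-hand side thus oscillates by $O(\ell^{-\kappa/2})$ on $[\ell^2,\ell^4]$. Summing over the intervals $[t,t^2],[t^2,t^4],\dots$ shows that it converges uniformly in $\lambda$, at a polynomial rate. The limit $\Psi_\beta$ is analytic, and $\Psi_\beta(0)=1$.

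Take logarithms on a smaller disc. Cauchy's formula then gives the statements about the variance and the other cumulants. Put $s^2=2\sigma^2\log t$. For real $|\xi|\le\lambda_0s/2$, the characteristic function of $\Delta(t)/s$ is $e^{-\xi^2/2}(1+O(|\xi|/s))$. Esseen's smoothing inequality gives the bound $C/s$ on the Kolmogorov distance. This proves (1).

\smallskip
\noindent\emph{Step 2: the two scaling limits.}
The corrector is bounded in $L^2$, so it does not contribute to (2). By \eqref{e:loc}, its covariance tends to zero at large time separation. Hence $\int\varphi(u)\cC(Tu)\dd u\to0$ in $L^2$. The term $\cC(0)$ is removed by $\int\varphi=0$. So the corrector does not contribute to (3) either.

Under $\P$, stationarity of the increments and \eqref{e:varG} give the limit (2) for $\mathsf G$. By dominated convergence they also give
$$
\Var\int\varphi(u)\mathsf G(Tu)\dd u=-\frac12\iint\varphi(u)\varphi(v)\Var\,\mathsf G(T|u-v|)\dd u\dd v
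\longrightarrow\sigma^2\iint\varphi(u)\varphi(v)\log\frac1{|u-v|}\dd u\dd v .
$$
In both cases, the part of the Wiener integral coming from a fixed interval $[-\ell,0]$ tends to zero in $L^2$. The remaining part is independent of $\mathsf g^\ell$. Letting $T\to\infty$ and then $\ell\to\infty$ shows that the weight does not change the limits. This proves (2) and (3).

\smallskip
\noindent\emph{Step 3: the running maximum.}
Condition on $X(0)$, and apply Theorem~\ref{t:exp}(1) at integer times $n$ with $r=(\log n)^{2/3}$. By the Borel--Cantelli lemma and Theorem~\ref{t:exp}(3), almost surely
$$
\sup_{n-1\le s\le n}\bigl|X_0(s)+H_0(\ii(1+cn))-G(n)\bigr|=o(\log n).
$$
For $2^k\le y\le2^{k+1}$, we have $|H_0(\ii y)|\le2\int P_{2^k}|h_0|$. By \eqref{e:hmom}, the right-hand side has $L^4$ norm $O(\sqrt k)$. Hence $H_0(\ii y)=o(\log y)$ almost surely.

It remains to treat $G$. We use the following consequence of Ding, Roy and Zeitouni~\cite[Theorem~1.2]{DRZ}. If a centred Gaussian vector indexed by $N$ consecutive integers has covariances $\log N-\log(1+|n-n'|)+O(1)$, then its expected maximum is $\sqrt2\log N+O(\log\log N)$. By \eqref{e:covG}, this applies to $G(n)/\sigma$ for $2^k\le n<2^{k+1}$. By Gaussian concentration, the maximum over this block differs from its mean by more than $\varepsilon k$ with probability at most $2e^{-\varepsilon^2k/C}$. These probabilities are summable. Thus $\max_{n\le t}G(n)/\log t\to\sqrt2\,\sigma$ almost surely, which proves (4).
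\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:det}]
We repeat the preceding proof without the weight. For $\ell^2\le t\le\ell^4$, Theorem~\ref{t:exp}(2) and \eqref{e:loc} give
$$
\bar\Delta(t)=U^\ell(t)+\bigl(G(t)-W^\ell(t)\bigr)+\cO(\ell^{-\kappa}).
$$
The two main terms are independent, and the second is Gaussian with variance $\sigma^2\log(t/\ell)+O(1/\ell)$. Neither depends on $X(0)$. Theorem~\ref{t:exp}(1) supplies the exponential moments, so Step~1 applies.

In Step~2, we replace \eqref{e:varG} by \eqref{e:covG}. It gives $\Var\,G(Tu)=\sigma^2\log T+O(1)$ and $\E[G(Tu)G(Tv)]\to\sigma^2\log\frac{u+v}{|u-v|}$ for $u\ne v$. In Step~3, Theorem~\ref{t:exp}(1) shows that $\E X_0(s)$ varies by a bounded amount on each unit time interval. Hence $\sup_{n-1\le s\le n}|\bar\Delta(s)-G(n)|=o(\log n)$ almost surely, and the same conclusion follows.
\end{proof}

\end{document}
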